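\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ct}[1]{\langle #1\rangle}

\title{\bf Vanishing regularization in planar phase transitions of fibrous biomaterials and crystals: almost finite interfacial energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider frame-indifferent multi-well energies in the plane, regularized by a higher gradient term with coefficient $\varepsilon^2$. The wells either have a common determinant, as for martensitic variants and nematic elastomers, or describe the loose and densified phases of a fibrous biomaterial. For every affine boundary datum in the interior of the quasiconvex hull, other than the wells themselves, we show that the minimal energy is $\varepsilon^{1-o(1)}$. This follows from the existence of exactly stress-free deformations with gradient in $W^{s,1}$, for any prescribed $s<1$. For the classical two-well problem only a small positive $s$ was known, while $s=1$ is excluded by the rigidity theorem of Dolzmann and M\"uller. The threshold between rigidity and flexibility is therefore exactly one derivative. The proof rests on an explicit zigzag front, across which an exact laminate ends within a distance proportional to its period.
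\end{abstract}

\section{Introduction}

Contracting cells force the surrounding collagen into mixtures of a loose and a densified phase \cite{G21}. Like twinning in shape-memory crystals \cite{BJ}, this is modelled by a frame-indifferent energy with several wells, regularized by a higher gradient term. The parameter $\varepsilon$ in that term fixes the width of the phase boundaries. Grekas, Koumatos, Makridakis and Rosakis \cite{GKMR} proved that a discontinuous Galerkin discretization of such an energy $\Gamma$-converges as the mesh size $h$ tends to zero with $\varepsilon$ fixed. They left open the limit $\varepsilon\to0$, which decides how much interface a minimizer contains. Our aim is to find the exponent of the minimal energy in this limit, for all affine data in the interior of the set of stress-free macroscopic strains.

The question has been open already for two crystalline wells $SO(2)A\cup SO(2)B$ with $\det A=\det B$. M\"uller and \v{S}ver\'ak \cite{MS} showed by convex integration that all interior data are attained by exactly stress-free deformations. Dolzmann and M\"uller \cite{DM} showed that a stress-free deformation whose phases have finite perimeter is locally a simple laminate. Between these results, Della Porta and R\"uland \cite{DPR}, following R\"uland, Zillinger and Zwicknagl \cite{RZZ}, constructed solutions with gradient in $W^{s,p}$ for $sp$ below a small positive number. The link between this regularity and energy scaling is explained in \cite{RTZ}. For certain other sets of wells, solutions of finite perimeter are known for special data and domains \cite{CKZ,CDRZZ}.

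The known scaling laws suggest that the exponent should be well below one. Branching of simple laminates costs $\varepsilon^{2/3}$ \cite{KM}. Chan and Conti \cite{CC} proved this law for two wells with equal determinant, for a datum on the boundary of the hull. Interior data require laminates of second order, and in the models without frame indifference studied in \cite{RT} these cost $\varepsilon^{1/2}$; see \cite{Ma} for a recent account. Lorent \cite{L06,L09} posed the problem for interior data and related a possible lower bound $\varepsilon^{1-\delta}$ to finite element approximation. We show that no such bound holds for the energy below.

\medskip\noindent
\emph{The model.} Let $\Omega\subset\R^2$ be a bounded Lipschitz domain and $F\in\R^{2\times2}$. We minimize
\begin{equation}\label{energy}
\Psi_\varepsilon[y]=\int_\Omega W(\nabla y)+\frac{\varepsilon^2}{2}|\nabla\nabla y|^2\,dx,
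\qquad y\in Fx+H^2_0(\Omega)^2,
\end{equation}
where $W\ge0$ is continuous and vanishes exactly on a compact, frame-indifferent set $K$. We treat every such $K$ on which the determinant is a positive constant. We also treat the two isotropic wells of the fibrous model in \cite{GKMR}, whose determinants differ.

\medskip\noindent
\emph{Constructions and results.} Let $F$ lie in the interior of the quasiconvex hull of $K$, and let $0<s<1$. Theorems \ref{thm:two}, \ref{thm:I} and \ref{thm:II} produce a piecewise affine $y$ with boundary values $Fx$ and $\nabla y\in K$ almost everywhere, whose interfaces have box dimension at most $2-s$. Since $s$ is arbitrary, for every $s<1$ there is a solution with $\nabla y\in W^{s,1}$ (Theorem \ref{thm:reg}). If $F\notin K$, then
\begin{equation}\label{law}
c\,\varepsilon\le\inf\Psi_\varepsilon\le C_s\,\varepsilon^{s}\qquad\text{for every }s<1 .
\end{equation}
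The discrete minima of \cite{GKMR} are at most $C_s(\varepsilon+h)^s$ (Theorem \ref{thm:energy}).

The idea is as follows. Suppose that $N$ exact twins filling a unit square can be ended in a zone of width $C/N$, in which the gradient is back in the interior of the hull. Then the problem is reduced to $C'N$ similar problems of size $1/N$, and iteration gives interfaces of dimension about $1+\log C'/\log N$. Such a zone is constructed in Proposition \ref{prop:front}. For two wells it can only be placed along certain directions. Lemma \ref{lem:geom} provides a second-order laminate all of whose interfaces have such directions.

Several ingredients are borrowed. Repeated replacement on affine pieces, with control of the size of the interfaces, follows \cite{MS,RZZ,DPR}. The rhombus in Lemma \ref{lem:rhombus} is a skew version of a standard construction \cite{Ki}. Piecewise affine oscillations with prescribed determinant were constructed in \cite{MS,Co}; we use a generating function and the element of Powell and Sabin \cite{PS}. The vertices of our front resemble those of crossing twins \cite{Bh}. The new points are the exact termination of a laminate and the choice of laminate to which it applies.

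Section \ref{sec:cont} describes the wells and the measure of interface that we use, and Section \ref{sec:prelim} collects preliminary results. The front is constructed in Section \ref{sec:front}. Section \ref{sec:two} treats two wells, Section \ref{sec:I} arbitrary wells of equal determinant, and Section \ref{sec:II} the fibrous model. Regularity and energy bounds are deduced in Section \ref{sec:energy}.

\section{The Continuum Problem}\label{sec:cont}

Let $\lambda_1\ge\lambda_2$ denote the singular values of a matrix. We consider two classes of wells.
\begin{itemize}
\item[(I)] $K$ is compact, $SO(2)K=K$, and $\det=d>0$ on $K$. We set
\[
U(K)=\Big\{F:\ \det F=d,\ \ |Fe|<\max_{A\in K}|Ae|\ \text{ for all }e\in S^1\Big\}.
\]
\item[(II)] $K=SO(2)\cup K_0$, where $K_0=SO(2)\operatorname{diag}(a_1,a_2)SO(2)$, $0<a_2<1<a_1$ and $a_1a_2<1$. With $\kappa=(a_1-a_2)/(1-a_1a_2)$ we set
\[
U(K)=\{F:\ a_1a_2<\det F<1,\ \ \lambda_1-\lambda_2<\kappa(1-\det F)\}.
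\]
\end{itemize}
Class (I) contains any family of symmetry-related planar variants, and the nematic well $K_0$. Class (II) is the situation described in \cite[\S8]{GKMR}, with $(a_1,a_2)=(1.06,0.2)$. There a null Lagrangian is first subtracted from the energy, which changes \eqref{energy} only by a constant.

The functions $|Fe|$ and $\lambda_1-\lambda_2=(|F|^2-2\det F)^{1/2}$ are convex, and $\det$ is a null Lagrangian. Hence the non-strict versions of the conditions defining $U(K)$ hold on the quasiconvex hull $K^{qc}$. Our theorems show that $U(K)\subset K^{qc}$. Thus $U(K)$ is the interior of $K^{qc}$, relative to $\{\det=d\}$ in case (I). For the hull in that case see also \cite{BD}.

We fix $s\in(0,1)$. The \emph{content} of a bounded open set $\omega\subset\R^2$ is
\[
\ct\omega=\int_\omega\dist(x,\partial\omega)^{-s}\,dx .
\]
It is finite for Lipschitz domains. From now on $\omega$ denotes any bounded open set of finite content.

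\begin{Definition}
A \emph{piecewise affine map on $\omega$ with boundary values $F$} is a Lipschitz map $y:\R^2\to\R^2$ equal to $Fx$ outside $\omega$, together with countably many disjoint open \emph{pieces} $\omega_i\subset\omega$. The pieces cover $\omega$ up to a null set, and $y$ is affine on each. The content of a family of pieces is the sum of their contents.

The matrix $F$ is \emph{solvable}, with constant $M$, if every $\omega$ carries such a map with $\nabla y\in K$ a.e.\ and $\sum_i\ct{\omega_i}\le M\ct\omega$.
\end{Definition}

\section{Preliminary results}\label{sec:prelim}

For $t=(t_1,t_2)$ let $t^\perp=(t_2,-t_1)$ and $X_t=t\otimes t^\perp$. Then $X_t^2=0$, $\det(I+\gamma X_t)=1$ and $X_{\lambda t}=\lambda^2X_t$. Moreover $L^{-1}X_tL=X_{L^{-1}t}$ if $\det L=1$. In particular the sign of a shear does not depend on the choice of oriented coordinates.

\subsection{Properties of the content}

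\begin{Lemma}\label{lem:content}
The following hold with constants depending only on $s$.
\begin{itemize}
\item[(a)] $\ct{x+\lambda\omega}=\lambda^{2-s}\ct\omega$. A linear map $L$ changes contents by a factor controlled by $|L|$ and $|L^{-1}|$.
\item[(b)] A convex polygon of diameter at most $\ell$, contained in a strip of width $w$, has content at most $C\ell w^{1-s}$.
\item[(c)] The sides $\ell_j$ of the Whitney squares of $\omega$ satisfy $\sum_j\ell_j^{2-s}\le C\ct\omega$.
\item[(d)] Remove from $\omega$ a locally finite family of closed convex sets $\Pi_j$, each meeting $\partial\omega$ and of diameter at most $\ell_j$. The remaining set has content at most $2\ct\omega+C\sum_j\ell_j^{2-s}$.
\end{itemize}
\end{Lemma}

\begin{proof}
Part (a) is a change of variables. In (b) the level sets of the distance to the boundary have length at most $\pi\ell$, and the distance is at most $w$. Part (c) holds because $\dist(x,\partial\omega)\le C\ell_j$ on the $j$th square.

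For (d), let $r(x)$ be the distance from $x$ to the boundary of the remaining set. If it is attained on $\partial\omega$, or on some $\Pi_j$ with $\ell_j\le r(x)$, then $\dist(x,\partial\omega)\le2r(x)$. Otherwise $r(x)=\dist(x,\Pi_j)<\ell_j$ for some $j$. The integral of $r^{-s}$ over these points is at most $C\ell_j^{2-s}$.
\end{proof}

We use two consequences repeatedly. First, a piecewise affine map on one parallelogram can be copied, by translation and dilation, into the cells of a Whitney decomposition of $\omega$ by parallelograms of that shape. This multiplies all contents by at most $C\ct\omega$, where $C$ depends on the shape. Second, we may replace a map on countably many of its pieces by piecewise affine maps with the same boundary values. The result is Lipschitz if the gradients are uniformly bounded.

\subsection{Cutting off a laminate}

A \emph{profile of width $w$} is a continuous $f:\R\to\R$ that vanishes outside an interval of length $w$, has at most five affine parts in it, and satisfies $\int f=0$. Slopes with mean zero that are arranged symmetrically about the midpoint always give a profile.

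\begin{Lemma}\label{lem:cut}
Let $f$ be a profile on $[0,w]$ with $|f'|\le M$, and let $\Lambda\ge C$. On $R=(0,\Lambda w)\times(0,w)$ there is a Lipschitz, piecewise affine map $\Phi$ such that:
\begin{itemize}
\item[(i)] $\Phi(x)=x+f(x_2)e_1$ on the left side of $R$, and $\Phi(x)=x$ on the other sides;
\item[(ii)] $\det\nabla\Phi=1$, and $\nabla\Phi$ is within $C/\Lambda$ of $\{I+\gamma e_1\otimes e_2:\min f'\le\gamma\le\max f'\}$;
\item[(iii)] the pieces have content at most $C\Lambda w^{2-s}$.
\end{itemize}
Here $C$ depends only on $M$ and $s$.
\end{Lemma}

\begin{proof}
Fix a smooth $\chi:[0,1]\to[0,1]$ equal to $1$ near $0$ and to $0$ near $1$, and put
\[
\psi^0(z)=\chi\Big(\frac{z_1}{\Lambda w}\Big)\int_0^{z_2}f .
\]
On each of the at most five horizontal rectangles where $f$ is affine, $|\nabla^3\psi^0|\le C/(\Lambda w)$.

Take a Whitney decomposition of each of these rectangles. Join the centre of every square to all vertices on its boundary. This gives a conforming triangulation with finitely many shapes. Let $\psi$ be the twelve-split Powell--Sabin interpolant of $\psi^0$ \cite{PS}. It is $C^1$ across the edges and quadratic on twelve subtriangles of each triangle. It is determined locally by the values and gradients at the vertices and the normal derivatives at the midpoints, and it reproduces quadratics. On a triangle of diameter $\ell\le w$, Taylor's formula therefore gives
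\[
|\nabla^j(\psi-\psi^0)|\le C\ell^{3-j}/(\Lambda w),\qquad j=0,1,2 .
\]
So $\psi$ and $\nabla\psi$ agree with $\psi^0$ and $\nabla\psi^0$ on the boundaries of the rectangles. Hence $\psi\in C^{1,1}(\overline R)$, and, with subscripts denoting derivatives,
\[
|\psi_{11}|+|\psi_{12}|+|\psi_{22}-\chi f'|\le C/\Lambda .
\]

Define $P(z)=(z_1,z_2+\psi_1)$ and $Q(z)=(z_1+\psi_2,z_2)$. Since $\psi_1=0$ on $\partial R$ and $|\psi_{12}|\le\frac12$, the map $P$ is bi-Lipschitz from $R$ onto itself and fixes $\partial R$. Let $\Phi=Q\circ P^{-1}$. The boundary values of $\psi_2$ give (i). Both $P$ and $Q$ have Jacobian $1+\psi_{12}$, and $\nabla\Phi=I+\psi_{22}e_1\otimes e_2+O(1/\Lambda)$, which gives (ii). The pieces are the images of the subtriangles under $P$, so (iii) follows from Lemma \ref{lem:content}(a)--(c).
\end{proof}

We now divide the pieces of a map into \emph{finished} ones and \emph{remaining} ones. The letter $\nu$ denotes exponents that depend only on $s$.

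\begin{Lemma}\label{lem:lam}
Let $|t|=1$ and $E_i=F(I+\gamma_iX_t)$, with $\gamma_1\le0\le\gamma_2$ and $|F|,|\gamma_i|\le M$. Let $\Lambda\ge C$ and $0<\eta<1$. Every $\omega$ carries a piecewise affine map with boundary values $F$ and Jacobian $\det F$ such that:
\begin{itemize}
\item[(i)] the finished pieces have gradient $E_1$ or $E_2$, and content at most $C(\Lambda/\eta)^\nu\ct\omega$;
\item[(ii)] the remaining pieces have gradient within $C/\Lambda$ of the segment $[E_1,E_2]$, and content at most $\eta\ct\omega$.
\end{itemize}
\end{Lemma}

\begin{proof}
We may assume $\gamma_1<0<\gamma_2$ and $t=e_1$, and work on the unit square. Cut it into $N>2\Lambda$ horizontal strips. In each strip use the map $F(x+f(x_2)e_1)$, where the profile $f$ produces three symmetric layers with gradients $E_1,E_2,E_1$. Cut it off at both ends by Lemma \ref{lem:cut}. The layers have content at most $CN^s$, and the end zones at most $C\Lambda N^{s-1}$. Take $N$ of order $(C\Lambda/\eta)^{1/(1-s)}$.
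\end{proof}

\subsection{Iteration}

\begin{Lemma}\label{lem:iter}
Let $\mathcal S,\mathcal K_0,\mathcal K_1,\dots$ be subsets of a ball in $\R^{2\times2}$. Suppose that, for every $j$, $F\in\mathcal K_j$ and $\omega$, there is a piecewise affine map on $\omega$ with boundary values $F$ such that:
\begin{itemize}
\item[(i)] the finished pieces have gradient in $\mathcal S$ and content at most $M^{j+1}\ct\omega$;
\item[(ii)] the remaining pieces have gradient in $\mathcal K_{j+1}$ and content at most $2^{-j}\ct\omega$.
\end{itemize}
Then, for $F\in\mathcal K_0$, every $\omega$ carries a piecewise affine map with boundary values $F$, gradient in $\mathcal S$, and content at most $C(M)\ct\omega$.
\end{Lemma}

\begin{proof}
Apply the hypothesis repeatedly on the remaining pieces. After $j$ steps these have content at most $2^{-j(j-1)/2}\ct\omega$, so their area tends to zero. The maps are uniformly Lipschitz and never change on a finished piece. They therefore converge uniformly to a piecewise affine map whose pieces are the finished ones. Their content is at most $\sum_jM^{j+1}2^{-j(j-1)/2}\ct\omega$.
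\end{proof}

\section{Termination of a Laminate}\label{sec:front}

Lemma \ref{lem:cut} perturbs the gradients in an uncontrolled direction. It cannot be applied to a laminate of the wells, since the gradient would leave the hull. We first move every layer strictly into the hull, across an exact front.

Let $\mu$ be a concave Lipschitz function on $\R^{2\times2}$; later $\mu$ will measure the depth inside the hull. Fix $c_0>0$. We call $t$ an \emph{entering direction} for $E$ if
\[
\mu\big(E(I+\sigma X_t)\big)\ge c_0\sigma\qquad\text{for }0<\sigma\le c_0 .
\]
Let
\[
E_i=F(I+\gamma_ie_1\otimes e_2),\quad \gamma_1<0<\gamma_2,\qquad F=\theta_1E_1+\theta_2E_2,\quad \theta_1+\theta_2=1 .
\]
Suppose that $t_i=(c_i,1)$ is entering for $E_i$, and set
\begin{equation}\label{tbar}
\bar t=\theta_1t_1+\theta_2t_2 .
\end{equation}
In this section constants depend only on $s$, $c_0$, the Lipschitz constant of $\mu$, and upper bounds for $|F|$, $|\gamma_i|$, $|c_i|$ and $(\gamma_2-\gamma_1)^{-1}$.

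\begin{Proposition}[The front]\label{prop:front}
Let $0<\sigma\le c$ and $\Lambda\ge C/\sigma$. Let $H$ be either half-plane bounded by a line parallel to $\bar t$. Let $v$ be a continuous map that equals an affine map $v_0$ with gradient $F$ in $H$, and has gradient $F(I+\sigma X_{\bar t})$ outside $H$. Let $f$ be a profile on an interval $J$ of length $w$, with slopes in $[\gamma_1,\gamma_2]$, and let $\Sigma=\{x\in H:x_2\in J\}$.

Then there are a closed parallelogram $\Pi$ and a Lipschitz map $y$, equal to $v$ outside $\Sigma\cup\Pi$, with the following properties.
\begin{itemize}
\item[(i)] $\Pi$ is attached to the end of $\Sigma$, outside $H$, and has diameter at most $C\Lambda w$. The direction in which it leaves $\partial H$ does not depend on $f$ or $J$.
\item[(ii)] A polygonal line within distance $Cw$ of the end of $\Sigma$ cuts $\Sigma\cup\Pi$ in two. On the unbounded part, $y=v_0+f(x_2)Fe_1$.
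\item[(iii)] On the bounded part $y$ is piecewise affine, with $\det\nabla y=\det F$, $\mu(\nabla y)\ge c\sigma$, and content at most $C\Lambda w^{2-s}$.
\item[(iv)] Each layer ends on one segment, whose direction depends only on the slope of $f$ in that layer and makes an angle at least $c$ with $e_1$. For the slope $\gamma_i$ the segment is parallel to $t_i$. Behind it lies a piece on which
\[
\nabla y=E_i(I+\sigma_iX_{t_i}),\qquad \sigma/2\le\sigma_i\le2\sigma .
\]
This piece is a trapezoid with angles in $[c,\pi-c]$, whose parallel sides start at the ends of the segment and have lengths in $[cw,Cw]$.
\end{itemize}
\end{Proposition}

\begin{proof}
We change variables by the shear that fixes $e_1$ and maps $e_2$ to $\bar t$. After a translation, and the symmetry $y(x)\mapsto-y(-x)$ if necessary, we may assume that $\bar t=e_2$, $H=\{x_1<0\}$, $J=[0,w]$ and $v_0=Fx$. Then $v=FSx$ outside $H$, where $S=I+\sigma e_2\otimes e_1$. Since
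\[
\theta_1c_1+\theta_2c_2=0=\theta_1\gamma_1+\theta_2\gamma_2,
\]
there is a bounded number $\rho$ with $c_i=-\rho\gamma_i$ for both $i$. Put $\tau=(\rho-1)\sigma$.

The front is the curve $\xi\mapsto(-\rho f(\xi),\xi)$. Along it, $x_2-\tau x_1=\xi+\rho\tau f(\xi)$. For small $\sigma$ this is an increasing function of $\xi$, so we can define $\tilde f$ by
\[
\tilde f\big(\xi+\rho\tau f(\xi)\big)=f(\xi).
\]
This is again a profile on $[0,w]$, because $\int\tilde f=\int f\,(1+\rho\tau f')=0$. Define
\begin{equation}\label{front}
\Phi(x)=\begin{cases}x+f(x_2)e_1&\text{to the left of the front},\\[2pt]
S\big(x+\tilde f(x_2-\tau x_1)\,(1,\tau)\big)&\text{to the right of the front}.\end{cases}
\end{equation}
At the point $(-\rho f,\xi)$ the second expression equals
\[
\big((1-\rho)f,\ \xi+\tau f+\sigma(1-\rho)f\big)=\big((1-\rho)f,\ \xi\big),
\]
and so does the first. Thus $\Phi$ is continuous. The front is a graph over $x_2$ and also over $x_2-\tau x_1$, and it coincides with $\partial H$ when either variable is outside $[0,w]$. Hence $F\Phi=v$ outside $\Sigma$ and the half-strip $\{x_1\ge0,\ 0\le x_2-\tau x_1\le w\}$.

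A layer with slope $\gamma$ ends on a segment parallel to $t_\gamma=(-\rho\gamma,1)$. Behind this segment,
\begin{equation}\label{push}
\nabla\Phi=S\Big(I+\frac{\gamma}{1+\rho\tau\gamma}(1,\tau)\otimes(-\tau,1)\Big)
=(I+\gamma e_1\otimes e_2)\Big(I+\frac{\sigma}{1+\rho\tau\gamma}X_{t_\gamma}\Big).
\end{equation}
Indeed, the two matrices agree on $t_\gamma$ by the continuity of $\Phi$, and both map $(1,\tau)$ to $(1,\tau+\sigma)$. For $\gamma=\gamma_i$ the second form gives the gradient claimed in (iv), and $\mu(F\nabla\Phi)\ge c_0\sigma/2$. By the first form, the gradients in all other layers lie on the segment joining these two. By concavity, $\mu\ge c_0\sigma/2$ on that segment.

In the coordinates $(x_1,\,x_2-\tau x_1)$, the map $S^{-1}\Phi$ to the right of the front is the horizontal shear with profile $\tilde f$. We cut it off by Lemma \ref{lem:cut}, starting at $x_1=w+|\rho|\max|f|$, and multiply the resulting map by $F$ to obtain $y$. The new gradients are within $C/\Lambda$ of the segment just described. They satisfy $\mu\ge c_0\sigma/4$ when $\Lambda\ge C/\sigma$. The content bound follows from Lemmas \ref{lem:content}(b) and \ref{lem:cut}.
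\end{proof}

\section{The Two-Well Problem}\label{sec:two}

\subsection{Geometry of the wells}

Let $K=SO(2)A\cup SO(2)B$ consist of two distinct wells with the same positive determinant. Then $A^TA-B^TB$ is indefinite, so there are exactly two directions $v_1,v_2$ with $|Av_i|=|Bv_i|$. The \emph{lens} of the two wells is
\[
\mathcal L(A,B)=\{F:\ \det F=\det A,\ \ |Fv_i|<|Av_i|\ \text{ for }i=1,2\}.
\]
Write $r(F)=Fe_1\cdot Fe_2$. After an orientation-preserving linear change of the reference coordinates, we may assume that $A$ and $B$ have unit columns and that
\[
r(A)=k,\qquad r(B)=-k,\qquad \det A=\det B=d=\sqrt{1-k^2},\qquad 0<k<1 .
\]
A matrix of determinant $d$ is determined, up to a rotation on the left, by $|Fe_1|$ and $r(F)$. Set
\[
\mu(F)=1-\max\{|Fe_1|,|Fe_2|\},\qquad U_m=\{F:\det F=d,\ \mu(F)\ge m\}.
\]
The lens is the union of the sets $U_m$, $m>0$. In this section constants depend only on $k$ and $s$.

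For $t=(c,1)$ and $F'=F(I+\sigma X_t)$ we have
\begin{equation}\label{columns}
\begin{aligned}
|F'e_1|^2&=|Fe_1|^2+2\sigma\big(c|Fe_1|^2+r(F)\big)+\sigma^2|Ft|^2,\\
|F'e_2|^2&=|Fe_2|^2-2\sigma c\big(c\,r(F)+|Fe_2|^2\big)+\sigma^2c^2|Ft|^2 .
\end{aligned}
\end{equation}
Define
\[
b=\frac{k^3}{4},\qquad T=(-b,1),\qquad \varsigma=\frac{2(k-b)}{1-2kb+b^2},\qquad E=A(I-\varsigma X_T).
\]

\begin{Lemma}\label{lem:geom}
The following hold, for a suitable constant $c_0$ in the definition of entering directions.
\begin{itemize}
\item[(a)] For small $\theta>0$, the matrix $G=(1-\theta)A+\theta E$ satisfies $c\theta\le1-|Ge_i|\le C\theta$ for $i=1,2$.
\item[(b)] The direction $(-2/k,1)$ is entering for $A$. Both $T$ and $e_2$ are entering for $E$.
\item[(c)] $E=\theta_AA'+\theta_BB'$, where $\theta_A=1-\theta_B=k^2/4$ and
\[
A'=E\big(I+2(k-b)e_1\otimes e_2\big)\in SO(2)A,\qquad B'=E(I-2b\,e_1\otimes e_2)\in SO(2)B .
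\]
Each of $T$ and $e_2$ has the form $\theta_A(c_A,1)+\theta_B(c_B,1)$, with $(c_A,1)$ entering for $A'$ and $(c_B,1)$ entering for $B'$.
\end{itemize}
\end{Lemma}

\begin{proof}
For $F=A$ and $t=T$, the coefficients of $\sigma$ in \eqref{columns} are $2(k-b)$ and $2b(1-kb)$. Both are positive, and $G$ corresponds to $\sigma=-\theta\varsigma$. This proves (a). Taking $\sigma=-\varsigma$, and using $|ET|^2=|AT|^2=1-2kb+b^2$ to find $r(E)$, we obtain
\[
|Ee_1|=1,\qquad |Ee_2|^2=1-4b(k-b)<1,\qquad r(E)=2b-k .
\]

By \eqref{columns}, the direction $(c,1)$ is entering for $A$ if $c<-1/k$, for $B$ if $0<c<k$, and for $E$ if $c<k-2b$. This proves (b).

We have $r(E(I+\gamma e_1\otimes e_2))=2b-k+\gamma$, which gives the decomposition in (c) with $\theta_A=b/k$. Finally, for $\bar c\in\{-b,0\}$ take $c_A=-2/k$ and
\[
c_B=\frac{\bar c+k/2}{1-k^2/4}\in\Big[\frac k4,\frac{2k}3\Big].
\]
Then $\theta_Ac_A+\theta_Bc_B=\bar c$.
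\end{proof}

So $G$ is a laminate of $A$ and $E$, and $E$ is a laminate of the wells. By (c), the twins in $E$ can be ended on lines parallel to $T$ or to $e_2$. These will be the directions of the sides of the $E$-layers.

\subsection{Two generations of layers}

Given a small $m>0$, we take $\theta$ to be a small fixed multiple of $m$ in Lemma \ref{lem:geom}(a), so that
\begin{equation}\label{G}
1-m<|Ge_i|\le1-cm,\qquad i=1,2 .
\end{equation}

\begin{Proposition}\label{prop:step}
Let $0<\eta\le m\le m_0$, where $m_0$ is a small constant. Every $\omega$ carries a piecewise affine map with boundary values $G$ such that:
\begin{itemize}
\item[(i)] the finished pieces have gradient in $K$ and content at most $C\eta^{-\nu}\ct\omega$;
\item[(ii)] the remaining pieces have gradient in $U_{cm}$ and content at most $\eta\ct\omega$.
\end{itemize}
\end{Proposition}

\begin{proof}
It suffices to work on one parallelogram of bounded distortion. Let $\sigma$ be a small fixed multiple of $m$, and then let $\Lambda$ be a large fixed multiple of $1/m$. Three more parameters, $N$, $\beta$ and $n$, are chosen in Step 4.

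\emph{Step 1: two shear bands.} After a rotation that makes $T$ horizontal, the pair $A,E$ with average $G$ has the form required in Section \ref{sec:front}. We use the entering directions $(-2/k,1)$ for $A$ and $e_2$ for $E$. Neither is parallel to $T$, so they can be normalized as required there. In Steps 1 and 2 we use coordinates of determinant one and bounded distortion in which $T$ is parallel to $e_1$ and the vector \eqref{tbar} is $e_2$. The domain is the unit square in these coordinates.

Let $w=1/N$ and $L=C\Lambda w$, where $L$ exceeds the diameter bound in Proposition \ref{prop:front}(i). Assume $12\Lambda L<1$. In each of the bands $0<x_1<4L$ and $1-4L<x_1<1$, replace $Gx$ by $G(x+g(x_1)e_2)$. Here $g$ is the profile with slopes $\sigma,-\sigma,\sigma$ on intervals of lengths $L,2L,L$. Cut off each band at the top and bottom by Lemma \ref{lem:cut}, with the axes exchanged, in rectangles of height $4\Lambda L$.

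All gradients are within $C(\sigma+1/\Lambda)$ of $G$, so they lie in $U_{cm}$. The gradient is $G$ between the bands. It is $G(I+\sigma X_{e_2})$ in the two innermost layers of the bands.

\emph{Step 2: layers of $A$ and $E$.} The matrix $Z=E(I+\sigma X_T)$ lies on the segment $[A,E]$, and $Z\in U_{cm}$ by Lemma \ref{lem:geom}(b). Fill the range of heights $(5\Lambda L,1-5\Lambda L)$, up to a remainder less than $w$, with horizontal strips of width $w$. In each strip, between the bands, insert five symmetric layers with gradients
\[
A,\quad Z,\quad E,\quad Z,\quad A
\]
and average $G$. The $Z$-layers are given thickness $\beta w$, with $\beta\le\theta/4$. The $E$-layer then has thickness at least $\theta w/2$. End every strip on both sides by Proposition \ref{prop:front}. The parallelograms $\Pi$ are disjoint and lie in the innermost layers of the bands.

The $A$-layers are finished, and have content at most $CN^s$. Apart from the layers just inserted, the pieces have gradients in $U_{cm}$ and consist of:
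\begin{itemize}
\item a bounded number of rectangles of width at most $C\Lambda^2w$, two of which have at most $N$ parallelograms $\Pi$ removed;
\item the four cut-off zones of Step 1;
\item at most $2N$ zones as in Proposition \ref{prop:front}(iii).
\end{itemize}
By Lemmas \ref{lem:content} and \ref{lem:cut}, the content of these pieces together with the $Z$-layers is at most
\begin{equation}\label{rest}
C\Lambda^3N^{s-1}+CN\beta^{1-s}.
\end{equation}

\emph{Step 3: twins inside the $E$-layers.} We return to the original coordinates. By Proposition \ref{prop:front}(iv), each $E$-layer $P$ is a parallelogram with sides parallel to $T$ and $e_2$. Across the first pair of sides lie $Z$-layers, with gradient $E(I+\sigma X_T)$. Across the second pair lie trapezoids with gradient $E(I+\sigma'X_{e_2})$, where $c\sigma\le\sigma'\le C\sigma$. Different $E$-layers have different neighbours. By Lemma \ref{lem:geom}(c), Proposition \ref{prop:front} applies to the horizontal laminate of $A'$ and $B'$ along each of the four sides of $P$.

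The polygon $P$ and its four neighbours have bounded diameters, angles in $[c,\pi-c]$, and sides of length at least $c\beta w$. For $x\in\partial P$ let $D(x)$ be the distance to the nearest vertex of $P$, and put $\varphi=c\beta w$. If $c$ is small, the disc $B(x,\varphi D(x))$ consists of one half-disc in $P$ and one half-disc in the neighbour. In particular, the discs $B(x,\varphi D(x)/4)$ centred on different sides are disjoint.

The heights of the vertices divide the projection of $P$ onto the $x_2$-axis into at most three intervals. Take a Whitney decomposition of each, and divide every Whitney interval into $n$ equal parts. This cuts $P$ into horizontal strips whose widths $w_j$ satisfy
\[
\sum_jw_j^{1-s}\le Cn^s,\qquad \sum_jw_j^{2-s}\le Cn^{s-1},
\]
and $D(x)\ge nw_j$ at the ends of the $j$th strip. In each strip insert three symmetric layers $A',B',A'$ with average $E$, and end them on both sides by Proposition \ref{prop:front}.

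Assume $n\ge C\Lambda/\varphi$. Then each front, together with its parallelogram $\Pi$, lies in a disc $B(x,\varphi D(x)/4)$ centred at the end of its strip. Hence the proposition is only used where the map has the required form, and constructions on different sides do not meet. On the same side the parallelograms have disjoint interiors, by Proposition \ref{prop:front}(i).

The layers of $A'$ and $B'$ are finished. Summed over all $P$, their content is at most $CNn^s$. All other new pieces have gradients in $U_{cm}$. We apply Lemma \ref{lem:content}(d) to the neighbours of the $E$-layers and use \eqref{rest}. The content of all remaining pieces is then at most
\begin{equation}\label{total}
C\Lambda^3N^{s-1}+CN\beta^{1-s}+CN\Lambda^2n^{s-1}.
\end{equation}

\emph{Step 4: choice of parameters.} We choose first $N$, then $\beta$, then $n$. Each is chosen so that the corresponding term of \eqref{total} is a small multiple of $\eta$, and so that the conditions $12\Lambda L<1$, $\beta\le\theta/4$ and $n\ge C\Lambda/\varphi$ hold. Since $\Lambda\le C/\eta$, $\theta\ge c\eta$ and $s<1$, this is possible with $N,\ 1/\beta,\ n\le C\eta^{-\nu}$. The finished content is at most $CN^s+CNn^s$, which gives (i).
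\end{proof}

\subsection{Solvability in the lens}

\begin{Theorem}\label{thm:two}
Let $K$ consist of two distinct wells with the same positive determinant. Every matrix in their lens is solvable, with a constant that is uniform on compact subsets of the lens.
\end{Theorem}

\begin{proof}
Let $F\in U_m$ with $m\le m_0$, and take $G$ as in \eqref{G}. Then $|Fe_i|<|Ge_i|$ for $i=1,2$. Along the line $F(I+\gamma e_2\otimes e_1)$ only the first column changes, and its length reaches $|Ge_1|$ in both directions. From each of these two endpoints we move along the shear line that changes only the second column, until its length reaches $|Ge_2|$. The four resulting matrices have the same column lengths and determinant as $G$. So they lie in $SO(2)G$ or in $SO(2)JGJ$, where $J=\operatorname{diag}(1,-1)$. All the segments involved lie in $U_{cm}$, by the concavity of $\mu$. Proposition \ref{prop:step} applies to these four matrices, because $K$ and $\mu$ are invariant under rotations on the left and under $F\mapsto JFJ$.

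Apply Lemma \ref{lem:lam}, with $\Lambda=C/m$, to the first segment. On its finished pieces apply the same lemma to the second segments, and on their finished pieces apply Proposition \ref{prop:step}. At each of the three stages choose $\eta$ so that the new remaining pieces have content at most $\frac m3\ct\omega$. The finished content of each stage is bounded by a power of $1/m$ times $\ct\omega$, so each $\eta$ can be taken to be a constant times a power of $m$.

We obtain finished pieces with gradient in $K$ and content at most $Cm^{-\nu}\ct\omega$. The remaining pieces have gradient in $U_{cm}$ and content at most $m\ct\omega$. We may assume $c\le\frac12$. Lemma \ref{lem:iter}, with $\mathcal S=K$ and $\mathcal K_j=U_{c^jm}$, completes the proof.
\end{proof}

\section{Arbitrary Wells of Equal Determinant}\label{sec:I}

\begin{Theorem}\label{thm:I}
If $K$ is of class (I), every $F\in U(K)$ is solvable.
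\end{Theorem}

\begin{proof}
We may assume $F\notin K$. By the compactness of $S^1$, we have $F\in U(K')$ for some finite union of wells $K'\subset K$. Choose a unit vector $t$ with $|Ft|\ne|At|$ for all $A\in K'$; only finitely many directions are excluded. The line $F(I+\gamma X_t)$ then avoids $K'$, and it leaves $U(K')$ in both directions.

Let $E$ be one of the two first exit points. Then $|Ev|\le\max_{K'}|Av|$ for all $v$, with equality for some unit vector $e$. Compare the one-sided derivatives of the two sides at $e$. It follows that $Ee\cdot Ee^\perp$ lies between the least and the greatest value of $Ae\cdot Ae^\perp$, taken over those $A\in K'$ with $|Ae|=|Ee|$. It lies strictly between them, since otherwise $E\in K'$. So $E$ is a proper convex combination of two matrices $A,B\in K'$, from distinct wells, with $Ae=Be=Ee$.

One of the two directions that define $\mathcal L(A,B)$ is $e$. For the other direction $v$, we have $Av\ne Bv$, so $|Ev|<|Av|$ by strict convexity. Hence all points of $U(K')$ near $E$ belong to $\mathcal L(A,B)$. We conclude that there are $\gamma_-<0<\gamma_+$ such that each matrix $F(I+\gamma_\pm X_t)$ lies in a lens of two wells of $K$.

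For small $\delta>0$, the set
\[
\mathcal S=\{F'(I+\gamma_\pm X_t):\ \det F'=d,\ |F'-F|\le\delta\}
\]
is a union of two compact subsets of these lenses. Let
\[
\mathcal K_j=\{F'(I+\gamma X_t):\ \det F'=d,\ |F'-F|\le(1-2^{-j})\delta,\ \gamma_-\le\gamma\le\gamma_+\}.
\]
Lemma \ref{lem:lam}, with $\Lambda=C2^j/\delta$ and $\eta=2^{-j-1}$, verifies the hypothesis of Lemma \ref{lem:iter}. We obtain a piecewise affine map with gradient in $\mathcal S$ and content at most $C\ct\omega$. Finally we apply Theorem \ref{thm:two} on each of its pieces.
\end{proof}

\section{Incorporating the Densified Phase}\label{sec:II}

In the fibrous model the two phases have different densities. This allows the loose phase to be inserted with finitely many pieces, without changing the determinant in the other phase.

\begin{Lemma}\label{lem:rhombus}
Let $Z-E=a\otimes n$ with $|n|=1$ and $\det Z>0$, and let $F=(1-\theta)E+\theta Z$ with $0<\theta<1$. On a suitable parallelogram there is a piecewise affine map with boundary values $F$ and five pieces. The gradient is $E$ on one piece, and is as close to $Z$ as we wish on the others. If $\det E\ne\det Z$, these other gradients can be taken to have determinant $\det Z$.
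\end{Lemma}

\begin{proof}
Let $p$ be any vector not parallel to $n$, and put $H(x)=\delta(1-|p\cdot x|)$. On the parallelogram $\{|n\cdot x|<H\}$ define $y=Fx+\phi(x)a$, where
\[
\phi=\begin{cases}-\theta\,n\cdot x&\text{if }|n\cdot x|\le(1-\theta)H,\\
(1-\theta)\big(n\cdot x-\operatorname{sign}(n\cdot x)H\big)&\text{otherwise}.\end{cases}
\]
The function $\phi$ is continuous and vanishes on the boundary. The gradients of $y$ are $E$ and $Z\pm(1-\theta)\delta\,a\otimes p$, and $\delta$ can be taken small.

If $\det E\ne\det Z$, then $n\cdot Z^{-1}a\ne0$. So we may take $p\ne0$ orthogonal to $Z^{-1}a$. Then $\det(Z+\lambda a\otimes p)=\det Z$ for all $\lambda$.
\end{proof}

\begin{Theorem}\label{thm:II}
If $K$ is of class (II), every $F\in U(K)$ is solvable.
\end{Theorem}

\begin{proof}
By Theorem \ref{thm:I}, every matrix in
\[
U(K_0)=\{G:\ \det G=a_1a_2,\ \ \lambda_1-\lambda_2<a_1-a_2\}
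\]
is solvable. Let $F\in U(K)$, and suppose first that $\lambda_1(F)>1$. Since $\det F<1$, some direction is unstretched by $F$. Thus $F=R(I+q\otimes n)$ with $R\in SO(2)$ and $|n|=1$. Then $\det F=1+q\cdot n$ and $\lambda_1-\lambda_2=|q|$. Put
\[
\theta=\frac{1-\det F}{1-a_1a_2}\in(0,1),\qquad Z=R(I+\theta^{-1}q\otimes n).
\]
Then $F=(1-\theta)R+\theta Z$ and $\det Z=a_1a_2$. Also $\theta^{-1}|q|<a_1-a_2$, so $Z\in U(K_0)$. Lemma \ref{lem:rhombus} gives five pieces, with gradient $R$ or in $U(K_0)$. Hence $F$ is solvable.

Suppose now that $\lambda_1(F)\le1$, and write $j=\det F$. Among matrices of determinant $j$, the condition $\lambda_1>1$ is equivalent to $\lambda_1-\lambda_2>1-j$. We have $\kappa>1$, because $(a_1-1)(1+a_2)>0$. Along the line $F(I+\gamma e_1\otimes e_2)$, the difference $\lambda_1-\lambda_2$ therefore takes a value in $(1-j,\kappa(1-j))$ on each side of $\gamma=0$. So $F$ lies on a rank-one segment with both ends in the open set $U(K)\cap\{\lambda_1>1\}$. Lemma \ref{lem:rhombus} reduces this case to the previous one.
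\end{proof}

\section{Regularity and Energy of Minimizers}\label{sec:energy}

In this section $K$ is of class (I) or (II), $F\in U(K)$, and $\Omega$ is a bounded Lipschitz domain. For any piecewise affine map, the definition of content gives
\begin{equation}\label{cheb}
\sum_i\big|\{x\in\omega_i:\dist(x,\partial\omega_i)\le r\}\big|\le r^s\sum_i\ct{\omega_i},\qquad r>0 .
\end{equation}

\begin{Theorem}\label{thm:reg}
For every $s\in(0,1)$ there is a Lipschitz map $y$ with $y=Fx$ on $\partial\Omega$ and $\nabla y\in K$ a.e., such that
\[
\nabla y\in W^{s',p}(\Omega)\qquad\text{whenever } s'>0,\ p\ge1,\ s'p<s .
\]
The map is locally affine outside a closed set of upper box dimension at most $2-s$.
\end{Theorem}

\begin{proof}
Take the map given by Theorem \ref{thm:I} or \ref{thm:II}. The dimension bound follows from \eqref{cheb}. The same inequality shows that the set where $\nabla y(x+z)\ne\nabla y(x)$ has area at most $C|z|^s$. Since $\nabla y$ is bounded,
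\[
\int_\Omega\int_\Omega\frac{|\nabla y(x)-\nabla y(x')|^p}{|x-x'|^{2+s'p}}\,dx\,dx'
\le C\int_{|z|\le\operatorname{diam}\Omega}|z|^{s-2-s'p}\,dz<\infty .\qedhere
\]
\end{proof}

\begin{Remark}[Sharpness]
For two wells, one derivative cannot be reached. Suppose that $\nabla y\in BV$. By \cite{DM}, $y$ is locally a simple laminate, whose interfaces are segments parallel to $v_1$ or $v_2$ with ends on $\partial\Omega$. Along such a segment $y$ is affine, with stretch $|Av_i|>|Fv_i|$. This contradicts the boundary condition. If there is no interface, then $F\in K$, which is false for $F$ in the lens.
\end{Remark}

For polygonal $\Omega$, let
\[
\Psi_{\varepsilon,h}[y_h]=\int_\Omega W(\nabla y_h)\,dx+\varepsilon^2\Psi^{ho}_h[y_h]
\]
be the $C^0$ interior penalty energy of \cite{GKMR}. It is defined on continuous Lagrange elements of degree at least two, on a shape regular mesh of size $h$, with boundary values $Fx$. We use only two properties of the nodal interpolant $I_h$. For smooth $v$ equal to $Fx$ near $\partial\Omega$,
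\begin{equation}\label{interp}
\|\nabla I_hv\|_{L^\infty}\le C\|\nabla v\|_{L^\infty},\qquad \Psi_h^{ho}[I_hv]\le C\|\nabla\nabla v\|_{L^2}^2 .
\end{equation}
They follow from the standard interpolation and trace estimates; see \cite[\S4]{GKMR}.

\begin{Theorem}\label{thm:energy}
For every $s\in(0,1)$ there is a constant $C_s$ such that, for $0<\varepsilon,h\le1$,
\[
\inf\Psi_\varepsilon\le C_s\,\varepsilon^s,\qquad \inf\Psi_{\varepsilon,h}\le C_s(\varepsilon+h)^s .
\]
The second bound also holds for $\varepsilon=0$. If $F\notin K$, then $\inf\Psi_\varepsilon\ge c\,\varepsilon$, and therefore
\[
\lim_{\varepsilon\to0}\frac{\log\inf\Psi_\varepsilon}{\log\varepsilon}=1 .
\]
\end{Theorem}

\begin{proof}
Let $r=\varepsilon$ for the continuous problem and $r=\varepsilon+h$ for the discrete one. Let $\omega$ be the union of the open Whitney squares of $\Omega$ with side at least $2r$. Then $\ct\omega\le C\ct\Omega$ and $|\Omega\setminus\omega|\le Cr^s$. Take a solution $y$ on $\omega$, and let $v$ be its convolution with a radial mollifier supported in $B(0,r)$. Then $v=Fx$ near $\partial\Omega$, $|\nabla v|\le C$ and $|\nabla\nabla v|\le C/r$.

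By \eqref{cheb}, every $x\in\Omega$ outside a set of area $Cr^s$ has the property that $B(x,2r)$ lies in one piece. For such $x$ the map $v$ is affine on $B(x,r)$, with gradient in $K$, and $I_hv=v$ on the element containing $x$. Using \eqref{interp}, we see that both $\Psi_\varepsilon[v]$ and $\Psi_{\varepsilon,h}[I_hv]$ are at most
\[
Cr^s(1+\varepsilon^2/r^2)\le Cr^s .
\]

For the lower bound, choose $\delta>0$ so that $W\ge c$ on the ball of radius $\delta$ about $F$. For an admissible $y$ let $\phi=(\delta-|\nabla y-F|)_+$. Then $\delta-\phi\in H^1_0(\Omega)$, $\phi\le CW(\nabla y)$, and $|\nabla\phi|\le CW(\nabla y)^{1/2}|\nabla\nabla y|$. The Poincar\'e and Young inequalities give
\[
\delta|\Omega|\le\int_\Omega\phi+C\int_\Omega|\nabla\phi|\le\frac C\varepsilon\,\Psi_\varepsilon[y].\qedhere
\]
\end{proof}

\begin{Remark}[Scope]
The test function above also satisfies $\varepsilon\int_\Omega|\nabla\nabla v|\le C\varepsilon^s$. So the upper bound holds equally for the total variation penalty of \cite{CC}, and the lower bound $\varepsilon^{2/3}$ proved there shows that the restriction to interior data cannot be dropped. We do not determine the factor $\varepsilon^{-o(1)}$ in \eqref{law}. We also do not treat two crystalline wells with different determinants, or data that force a nonzero relaxed energy, such as a strongly contracting cell.
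\end{Remark}

\end{document}
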